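\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\bdry}{\partial}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\def\co{\colon\thinspace}

\begin{document}

\title{On Liouville Cobordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Liouville manifold, cobordism, convexity, h-principle}
\subjclass{Primary 57R17; Secondary 53D35}

\begin{abstract}
We show that symplectic convexity places almost no restriction on topology in dimension $2n\geq 6$. Every open almost complex manifold built from handles of index at most $2n-2$ is a Liouville manifold. Every almost complex cobordism built from handles of index at most $2n-3$ is a Liouville cobordism, whatever contact structure is prescribed at its concave end.
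\end{abstract}

\maketitle

\section{Introduction}

This paper asks which smooth manifolds and cobordisms carry a convex exact symplectic form. Etnyre and Honda \cite{EH} constructed Stein cobordisms from any contact 3-manifold to a Stein fillable one, and from an overtwisted one to any other. Analogues of both results are now known in every dimension \cite{CoE, La, EM}. When the smooth cobordism is prescribed, there are two general existence theorems in dimension $2n\geq 6$. That of Eliashberg \cite{El90} allows any concave end, but only handles of index at most $n$. That of Eliashberg and Murphy \cite{EM} allows handles of higher index, but needs an overtwisted concave end, so it never produces a Liouville domain. Liouville domains with homology above the middle dimension have instead come from special constructions, such as those of \cite{Mc, Ge, Mi, MNW}. We remove the overtwistedness hypothesis for nearly all indices, at the price of not prescribing the convex end.

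All contact structures are cooriented. An {\it almost complex cobordism} from a closed, possibly empty, contact manifold $(Y,\xi)$ is a compact almost complex manifold $(W,J)$ with $\bdry W=\bdry_+W-Y$, such that $J$ restricts to a compatible complex structure on $\xi$. It has {\it type} at most $k$ if it is built from $Y\times[0,1]$ with handles of index at most $k$. We say that $(W,J)$ {\it is Liouville} if there is a 1-form $\lambda$ with the following properties. The form $d\lambda$ is symplectic and is compatible with a structure homotopic to $J$ rel $Y$. The Liouville field of $\lambda$ points in along $Y$ and out along $\bdry_+W$, and $\ker\lambda|_Y=\xi$. If $Y$ is empty, then $(W,\lambda)$ is a {\it Liouville domain}. We begin with:

\begin{thm}\label{thm1}
Let $(W,J)$ be an almost complex cobordism of dimension $2n\geq 6$ from any contact manifold. If $W$ has type at most $2n-3$, then $(W,J)$ is Liouville.
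\end{thm}

Handles of index $2n-2$ are much harder to attach, and most of the paper is about them. They are the first handles that can change the fundamental group of the boundary from above the middle dimension. Call a properly embedded 2-disk in $W$ {\it trivial} if it is a small disk in $\bdry_+W$ with its interior pushed into $W$. Removing a neighborhood of a trivial disk changes $W$ to the boundary connected sum $W\natural(S^{2n-3}\times D^3)$.

\begin{thm}\label{thm2}
Let $(W,J)$ be an almost complex cobordism of dimension $2n\geq 6$ from any contact manifold. If $W$ has type at most $2n-2$, then the exterior in $(W,J)$ of finitely many disjoint trivial disks is Liouville.
\end{thm}

The cobordism of Theorem \ref{thm2} lies inside $W$, so on an open manifold the disks can be pushed off to infinity. Following \cite{EG, CE}, a {\it Liouville manifold} is an exact symplectic manifold $(X,\lambda)$ which has a complete Liouville field and is exhausted by Liouville domains. Gromov \cite{Gr} proved that every open almost complex manifold has an exact symplectic form, with no control at infinity. Our main result makes this form convex.

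\begin{thm}\label{thm3}
Let $(X,J)$ be an open almost complex manifold of dimension $2n\geq 6$. Suppose $X$ has an exhausting Morse function whose critical points have index at most $2n-2$. Then $X$ has the structure of a Liouville manifold in the homotopy class of $J$.
\end{thm}

Every open $2n$-manifold has an exhausting Morse function with indices at most $2n-1$, so only the top index is excluded. By contrast, a Stein structure exists only if the indices can be taken to be at most $n$.

\begin{cor}\label{cor}
Each of the following is a Liouville manifold, provided it is almost complex and has dimension at least six:
\begin{enumerate}
\item the interior of a compact connected manifold $W$ for which $\bdry W$ is nonempty and connected and $\pi_1(\bdry W)\to\pi_1(W)$ is onto;
\item the complement of a point in a closed simply connected manifold;
\item the total space of a real vector bundle of rank at least two over a closed manifold.
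\end{enumerate}
\end{cor}

For example, $M\times\R^2$ is a Liouville manifold for every closed oriented 4-manifold $M$, and so is $S^{2n-2}\times\R^2$ for all $n\geq 3$. The restriction on the dimension is necessary. Suppose a Liouville domain in $S^2\times\R^2$ contained $S^2\times\{0\}$. We could perturb its symplectic form to give this sphere nonzero area, and then embed it in a closed symplectic manifold with $b_2^+>1$ by \cite{El04, Et}. Seiberg--Witten theory rules out a rationally essential sphere of square zero in such a manifold.

We do not treat handles of index $2n-1$, and we do not know whether the trivial disks in Theorem \ref{thm2} are needed. These two questions stand between our results and a complete topological characterization of Liouville domains above dimension four.

Theorem \ref{thm1} is a short consequence of two deep theorems. We apply \cite{EM} to an overtwisted submanifold of codimension two, which exists in any contact manifold by \cite{CPP}. For Theorem \ref{thm2} the overtwisted end has to be removed. Its cancelling handles are immersed, and we make them embedded by passing to a branched double cover. We have little control over the topology of this cover. However, its product with an annulus embeds in the handle we wish to attach, and that turns out to be enough.

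We use \cite{CE} as our reference for Weinstein handles and for the standard h-principles, and \cite{HH, Sa} for convex hypersurfaces and contact handles.

\section{Handle attachments}\label{sect2}

We collect here the facts about gluing and about formal data that are used throughout. A {\it generalized handle} is a compact exact symplectic manifold $(T,\lambda_T)$ with corners, with $\bdry T=\bdry_-T\cup\bdry_+T$, whose Liouville field points in along $\bdry_-T$ and out along $\bdry_+T$. This is a sutured Liouville cobordism in the language of \cite{EM}.

\begin{lem}\label{glue}
If $T$ is attached to $Y\times[0,1]$ by a contact embedding of $\bdry_-T$ in $Y\times\{1\}$, then the result is a Liouville cobordism from $(Y,\xi)$.
\end{lem}

\begin{proof}
Extend $\lambda_T|_{\bdry_-T}$ to a contact form on $Y$, and identify $Y\times[0,1]$ with a collar below its graph in the symplectization. The two Liouville forms fit together. The Liouville field points out along every face of the new upper boundary, so the corners can be rounded transversely to it.
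\end{proof}

From now on we round such corners without comment. After rescaling and inserting collars, Liouville cobordisms can be stacked. Hence we may always deal with one handle at a time.

\begin{thm}[Eliashberg \cite{El90, CE}]\label{weinstein}
An almost complex cobordism of dimension $2n\geq 6$ and type at most $n$ is Liouville.
\end{thm}

Put $\Gamma_n=SO(2n)/U(n)$. The fibration $\Gamma_n\to\Gamma_{n+1}\to S^{2n}$ shows that the pair $(\Gamma_{n+1},\Gamma_n)$ is $(2n-1)$-connected. Obstruction theory therefore gives:

\begin{lem}\label{stable}
Consider an oriented real vector bundle of rank $2n$ over a relative CW complex of dimension $d$, with a complex structure over the subspace. If $d\leq 2n-1$, then every stable complex structure extending it comes from a complex structure extending it. If $d\leq 2n-2$, then this complex structure is unique up to homotopy rel the subspace.
\end{lem}

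An almost contact structure on $Y$ is a complex structure on $TY\oplus\R$. A {\it formal contact embedding} is a smooth embedding together with a homotopy of its differential, through monomorphisms, to one which respects the cooriented contact planes and their conformal symplectic structures.

\section{Overtwisted submanifolds}\label{sect3}

This section contains the proof of Theorem \ref{thm1}, which rests on three h-principles.

\begin{thm}[Borman--Eliashberg--Murphy \cite{BEM}; Eliashberg in dimension three]\label{bem}
Every almost contact structure on a closed manifold is homotopic to an overtwisted contact structure. If it is already contact near a closed subset, then it is homotopic to a contact structure rel that subset.
\end{thm}

\begin{thm}[Eliashberg--Murphy {\cite[Theorem 1.1]{EM}}]\label{em}
Let $(C,J)$ be a connected almost complex cobordism of dimension $2m\geq 4$ between nonempty contact manifolds. Suppose some component of the concave end is overtwisted. If $m=2$, suppose the same of the convex end. Then $C$ is a Liouville cobordism between these contact manifolds, in the homotopy class of $J$ rel boundary.
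\end{thm}

\begin{thm}[Casals--Pancholi--Presas \cite{CPP}]\label{cpp}
A codimension two formal contact embedding of a closed contact manifold in a contact manifold of dimension at least five is isotopic, through formal contact embeddings, to a contact embedding.
\end{thm}

In Theorem \ref{cpp} the source may be overtwisted while the target is tight. Such a submanifold has only thin standard neighborhoods, but a thin neighborhood is all we need.

\begin{proof}[Proof of Theorem \ref{thm1}]
By Theorem \ref{weinstein} we may assume that $W$ consists of one handle of index $k$, where $n<k\leq 2n-3$. In particular $n\geq 4$. Inside the attaching region take
$$B=S^{k-1}\times S^{2n-k-2}\subset S^{k-1}\times D^{2n-k},$$
where $S^{2n-k-2}$ is an unknotted sphere of codimension two through the center of the disk. Let $C$ be the $(2n-2)$-dimensional cobordism obtained from $B\times[0,1]$ by attaching a $k$-handle along $S^{k-1}\times\{0\}$ with the product framing. Then $W$ is obtained from $Y\times[0,1]$ by attaching $C\times D^2$ along a tubular neighborhood $B\times D^2$.

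Since $C$ has the homotopy type of a complex of dimension $2n-3$, Lemma \ref{stable} lets us deform $J$ along $C\times D^2$ to a product $J_C\oplus i$. Use Theorem \ref{bem} to give both ends of $C$ overtwisted contact structures in the classes induced by $J_C$. By Theorem \ref{em}, $C$ carries a Liouville form $\lambda_C$ in the class of $J_C$.

Our deformation of $J$ makes the inclusion $B\to Y$ a formal contact embedding with trivialized normal bundle. By Theorem \ref{cpp} we may isotop it to a contact embedding, carrying the formal data along. For small $\epsilon$ the contact neighborhood theorem extends it to a contact embedding of
$$\bigl(B\times D^2(\epsilon),\ \lambda_C|_B+\tfrac12r^2d\theta\bigr).$$
This is the negative boundary of the generalized handle $(C\times D^2(\epsilon),\lambda_C+\frac12r^2d\theta)$. Lemma \ref{glue} now gives a Liouville form on $W$ in the class of $J$.
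\end{proof}

\section{Branched covers}\label{sect4}

Our goal here is to enlarge a given Weinstein domain to a Liouville domain which resembles its punctured double. Let $P$ be a connected Weinstein domain of dimension $2m\geq 4$ with $\pi_1(P)\cong\Z$. Put $DP=\bdry(P\times[-1,1])$ and identify $P$ with $P\times\{1\}$. Let $G_0$ be the complement in $DP$ of a small open ball away from $P$. Then $G_0$ inherits a stable complex structure from $P$. As $P\times[-1,1]$ has a spine of codimension at least three, the inclusion $P\to G_0$ is an isomorphism on $\pi_1$.

\begin{prop}\label{cover}
There are a connected Liouville domain $G$ containing $P$ as a Liouville subdomain, and a smooth embedding $G\to G_0\times\C$ with trivialized normal bundle, such that:
\begin{enumerate}
\item on $P$ the embedding is $x\mapsto(x,1)$, with the obvious normal framing;
\item the stable complex structure induced on $G$ by the embedding is homotopic rel $P$ to that of its symplectic form;
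\item $\bdry G$ is connected, and $\pi_1(G)\to\pi_1(G_0)$ is onto with kernel the normal closure of the image of $\pi_1(\bdry G)$.
\end{enumerate}
\end{prop}

We will obtain $G$ from a double cover branched along a Donaldson hypersurface. Such hypersurfaces were constructed in the complement of an isotropic submanifold in \cite{AGM}, of an immersed one in \cite{PT}, and of a Weinstein domain in \cite{MT}. Convex boundaries were treated in \cite{Pr}. We need a version with both kinds of boundary and with prescribed linking numbers, and we derive it from the following result.

Given an exact symplectic manifold $(X,\omega=d\lambda)$ with a compatible $J$, we give the trivial line bundle the connection $\nabla=d-ik\lambda$. All norms are taken in the metric $k\omega(\cdot,J\cdot)$.

\begin{thm}[Donaldson \cite{Do}, Mohsen \cite{Mo}]\label{mohsen}
Let $K\subset X$ be compact, and let $M\subset X$ be a closed real hypersurface with complex tangencies $\xi$. There are constants $c,\eta>0$ such that for every large $k$ there is a section $s$ with
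$$|s|+|\nabla s|+|\nabla^2s|\leq c,\qquad |\dbar s|+|\nabla\dbar s|\leq ck^{-1/2},$$
which satisfies $\max(|s|,|\nabla s|)\geq\eta$ on $K$ and $\max(|s|,|(\nabla s)|_\xi|)\geq\eta$ on $M$.
\end{thm}

The estimate along $M$ is proved in \cite[Section 2.2]{Mo}, by an arbitrarily small perturbation of a given section and with no compactness assumption on $X$. The estimate on $K$ is Donaldson's, whose argument is local. It also follows from Mohsen's result, applied to a hypersurface in $X\times\C$ which contains a neighborhood of $K\times S^1$ in $X\times S^1$.

Now let $(Z,\lambda)$ be a compact exact symplectic $2m$-manifold. Let $V\subset Z$ be a compact domain whose complement is a cobordism from a hypersurface $Y'\subset\bdry V$ to a part $\bdry_+Z$ of $\bdry Z$. Assume the Liouville field of $\lambda$ points out along $\bdry_+Z$. Assume also that $d\lambda$ has a primitive $\lambda_V$ on $V$ whose Liouville field points out of $V$ along $Y'$. Write $V^-$ for $V$ with a thin collar of $Y'$ removed.

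\begin{lem}\label{divisor}
Let $\tau_k\co V\to S^1$ be maps for which the forms
$$\gamma_k=k(\lambda-\lambda_V)-d\arg\tau_k$$
are bounded in $C^\infty$ with respect to a fixed metric. For large $k$ there is a function $\sigma\co Z\to\C$, equal to $\tau_k$ on $V^-$, with the following properties.
\begin{enumerate}
\item Both $\sigma$ and $\sigma|_{\bdry_+Z}$ vanish transversely. With the orientations given by $\sigma$, the zero set $H$ is symplectic and $\bdry H$ is a positive contact submanifold of $\bdry_+Z$.
\item The complement of a regular neighborhood of $H\cup\bdry_+Z$ is obtained from $V^-$ by attaching handles of index at most $m$.
\end{enumerate}
\end{lem}

\begin{proof}
Move $Y'$ slightly into $V$. Then $Y'=\{t=1\}$ in a collar $1-\delta\leq t\leq 1+\delta$ in $V\setminus V^-$ on which $\lambda_V=t\alpha$. Write $\lambda=t\alpha$ near $\bdry_+Z=\{t=1\}$ in the same way, and extend $Z$ slightly beyond $\bdry_+Z$. Choose a compatible $J$ which, in both collars, preserves the contact planes $\xi$ and takes $t\bdry_t$ to the Reeb field. With $d^cf=-df\circ J$ we then have $d^ct=t\alpha$, and $dt+it\alpha$ has type $(1,0)$. Let $Z_1$ be the part of $Z$ between the level $t=1-\delta$ of the first collar and $\bdry_+Z$. Theorem \ref{mohsen}, applied to $K=Z_1$ and $M=Y'\cup\bdry_+Z$, gives a section $s_1$.

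In the first collar put $s_0=e^{-k(t-1)}\tau_k$, so that
\begin{equation}\label{s0}
\nabla s_0=-\bigl(k(dt+it\alpha)+i\gamma_k\bigr)s_0.
\end{equation}
The form $k(dt+it\alpha)$ vanishes on $\xi$ and has norm comparable to $k^{1/2}$, while $|\gamma_k|+|\nabla\gamma_k|=O(k^{-1/2})$. Cut $s_0$ off in the region $t\geq 1+\delta/2$, where it is exponentially small, and set $s=s_0+s_1$ on $Z_1$. By (\ref{s0}),
\begin{equation}\label{dbar}
|\dbar s|=O(k^{-1/2})(1+|s|),\qquad |\nabla\dbar s|=O(k^{-1/2})(1+|s|+|\nabla s|).
\end{equation}

We claim that, for large $k$, we have $|\nabla s|\geq\eta/2$ wherever $|s|\leq\eta/4$. There are three cases. If $|s_0|\leq 1/k$, then $\nabla s_0=O(k^{-1/2})$ and the claim follows from the estimate for $s_1$ on $Z_1$. If $|s_0|\geq\eta/4$, then $|\nabla s_0|$ is at least a constant times $k^{1/2}$, while $\nabla s_1$ is bounded. In the remaining case $|t-1|=O(k^{-1}\log k)$, so the point lies at distance $O(k^{-1/2}\log k)$ from $Y'$. Since $|s_1|\leq\eta/2$ there, the estimate along $Y'$ gives $|(\nabla s_1)|_\xi|\geq\eta-o(1)$. But $(\nabla s_0)|_\xi=O(k^{-1/2})$ by (\ref{s0}), and the claim follows.

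Consequently $|\dbar s|<|\bdry s|$ along $H=s^{-1}(0)$. Along $\bdry H$ we have $s=s_1$, and the same inequality holds for the restrictions to $\xi$. This proves (1) for $s$. Near $t=1-\delta$ the term $s_0$ dominates, so we can modify $s$ there, without creating zeros, to a function $\sigma$ which extends by $\tau_k$.

For (2), let $\phi=-\log|s|$ on $Z_1\setminus H$. Then
\begin{equation}\label{levi}
dd^c\phi=k\omega+2\,d\,\mathrm{Im}(\dbar s/s).
\end{equation}
Let $\chi(t)$ be a convex nondecreasing function on the second collar, supported within distance $1/k$ of $\bdry_+Z$ and equal to $-\log(1-t)$ up to a constant near $t=1$. Put $\psi=\phi+\chi$. This function tends to infinity along $H\cup\bdry_+Z$, and $\bdry_t\psi>0$ along the lower boundary of $Z_1$.

Consider a critical point of $\psi$. Outside the support of $\chi$ we have $d\phi=0$, so $\nabla s/s$ is imaginary and $|\nabla s|$ is at most a constant times $|\dbar s|$. By (\ref{dbar}) and the claim, $|s|\geq\eta/4$. In the support of $\chi$ we have $d\phi|_\xi=0$, so $(\nabla s)|_\xi=O(k^{-1/2})$, and the estimate along $\bdry_+Z$ again gives $|s|\geq\eta/4$. In both cases $|\nabla s|/|s|$ is bounded. Thus the critical set is compact, and on it $dd^c\phi=k\omega+O(k^{-1/2})$ by (\ref{dbar}) and (\ref{levi}). Since $dd^c\chi$ is nonnegative on complex lines, the Hessian of $\psi$ has positive trace on every complex line. It therefore has at least $m$ positive eigenvalues. A small perturbation of $\psi$ is a Morse function with indices at most $m$, which proves (2).
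\end{proof}

Let $S_-$ be the contact $(2m-1)$-sphere given by the open book with page $T^*S^{m-1}$ and monodromy a negative Dehn twist. It is overtwisted; this is classical for $m=2$ and is proved in \cite{CMP} for $m>2$. Let $\Lambda\subset S_-$ be the Legendrian link formed by the zero sections of two pages. Surgery on $\Lambda$ adds two positive Dehn twists. So attaching Weinstein handles along $\Lambda$ gives a cobordism $E$ from $S_-$ to the standard contact sphere.

\begin{lem}\label{immersed}
Each component of $\Lambda$ is the negative boundary of an immersed Lagrangian disk in the symplectization $[0,\infty)\times S_-$, cylindrical near its boundary.
\end{lem}

\begin{proof}
By the Gromov--Lees h-principle \cite{Gr} it is enough to find a formal Lagrangian disk, since the area condition holds by Stokes' theorem. The obstruction is the rotation class $\kappa\in\pi_{m-1}(U(m))$ of the component, and this group is $0$ or $\Z$. A reflection of $S^{m-1}$ commutes with the Dehn twist. It therefore induces a contactomorphism of $S_-$ which maps the component to itself by that reflection. Hence $\kappa=-\kappa$, and so $\kappa=0$.
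\end{proof}

\begin{proof}[Proof of Proposition \ref{cover}]
Choose a ball $B$ in the interior of $G_0\setminus P$, and an arc $\ell$ in $G_0\setminus P$ from $\bdry B$ to $\bdry G_0$. Let $Z=G_0\setminus\mathrm{int}\,B$. Then $Z$ is a boundary connected sum of $\bdry B\times[0,1]$ and a copy of $G_0$. By Lemma \ref{stable} it has an almost complex structure which extends that of $P$, induces $S_-$ on $\bdry B$, and lies in the given stable class on $Z\setminus\ell$. Put an overtwisted contact structure on $\bdry G_0$ and apply Theorem \ref{em} to the complement of $P$ in $Z$. We get a Liouville form $\lambda$ on $Z$ which extends that of $P$, with concave end $S_-$ and convex end $\bdry G_0$.

\smallskip
{\it The branch locus.} Let $\Lambda_+$ and $\Lambda_-$ be disjoint Legendrian isotopic copies of $\Lambda$. Lengthen the collar of $S_-$ in $Z$. By Lemma \ref{immersed}, the links bound a Lagrangian immersion $f\co\Delta_+\sqcup\Delta_-\to Z$ in this collar, where each $\Delta_\pm$ is a pair of disks. We may assume that $f$ has only transverse double points.

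The union of $S_-$ and the image of $f$ has a regular neighborhood $V_1$ which is obtained by attaching Weinstein handles and plumbing them at the double points. Thus $V_1$ is a Weinstein cobordism for a primitive $\lambda_V$ of $d\lambda$ which equals $\lambda$ near $S_-$. (Use a Liouville field on the handles which is tangent to the cores and radial near the preimages of the double points.) Let $V$ be the disjoint union of $V_1$ and a slight enlargement of $P$. On the latter put $\lambda_V=\lambda$.

For every double point whose two branches lie in the same $\Delta_\pm$, select one of its preimages. Let $h\co\Delta_+\sqcup\Delta_-\to[0,1]$ be equal to $1$ near the selected points and supported close to them. Then $e^{2\pi ih}$ descends to the image of $f$. It extends to a map $\tau\co V\to S^1$ which is $1$ near $S_-$ and near $P$.

The closed form $\lambda-\lambda_V$ defines a class in $H^1(V_1,S_-;\R)$, and the quotient of this space by twice its integral lattice is compact. So there are maps $u_k\co V\to S^1$, equal to $1$ near $S_-$ and near $P$, for which $\tau_k=\tau u_k^2$ satisfies the hypothesis of Lemma \ref{divisor}. Fix a large $k$, let $\sigma$ and $H$ be given by that lemma, and extend $\sigma$ by $1$ over $B$.

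\smallskip
{\it The cover.} Let
$$\widetilde G=\{(x,y)\in G_0\times\C: y^2=\sigma(x)\},$$
with projection $\pi\co\widetilde G\to G_0$, and put $\widetilde Z=\pi^{-1}(Z)$. Following the usual construction \cite{Go, Gi}, set
$$\widetilde\lambda=\pi^*\lambda+\epsilon\rho\,\mathrm{Im}(\overline y\,dy),$$
where the function $\rho$ is $1$ near $H$ and $0$ on $V^-$. Expand $(d\widetilde\lambda)^m$ in powers of $\epsilon$. The constant term is positive off $\pi^{-1}(H)$ and vanishes on it, and the linear term is positive on $\pi^{-1}(H)$ because $H$ is symplectic. The same is true of $\widetilde\lambda\wedge(d\widetilde\lambda)^{m-1}$ on $\bdry\widetilde G$, because $\bdry H$ is contact. So for small $\epsilon$ the form $\widetilde\lambda$ makes $\widetilde Z$ a Liouville cobordism from $S_-\times\{\pm1\}$ to $\bdry\widetilde G$. It contains $P\times\{1\}$ as a Liouville subdomain.

This argument also applies as we deform $\rho$ linearly to the constant $1$. At the end of the deformation $\widetilde Z$ is a symplectic submanifold of the product $Z\times\C$. Hence its stable complex structure is the one induced by the embedding, with the normal framing given by $y^2-\sigma$.

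Now lift $f$ to $\widetilde Z$ by taking $y=\pm e^{\pi ih}\,(u_k\circ f)$ on $\Delta_\pm$. At every double point the two branches have opposite values of $y$. The lift is therefore a Lagrangian embedding, and the boundary of $\Delta_\pm$ is $\Lambda_\pm\times\{\pm1\}$. A neighborhood of the concave end and the lifted disks consists of two disjoint copies $E_\pm$ of $E$. Since $H^1(E,S_-;\R)=0$, we can add an exact form to $\widetilde\lambda$, supported near $E_\pm$, so that these become Liouville subcobordisms. Their convex ends are standard spheres. Remove $E_\pm$ and glue in two star-shaped balls. The result is our Liouville domain $G$.

We may assume that $\ell$ misses $H$ and the image of $f$, and that its two lifts meet $E_\pm$ only in initial segments. Delete from $G$ the two new balls and neighborhoods of the lifted arcs. What remains is a copy of $G$, isotopic to $G$ rel $P$, which lies in $\pi^{-1}(Z\setminus\ell)$. This gives an embedding in $G_0\times\C$ satisfying (1) and (2).

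\smallskip
{\it The fundamental group.} We obtain $\widetilde G$ from $G$ by replacing two balls with simply connected manifolds. So it suffices to prove (3) for $\widetilde G$. Let $\nu$ be a regular neighborhood of $H\cup\bdry G_0$. By Lemma \ref{divisor}, the complement of $\nu$ in $G_0$ is built from handles of index at most $m$. Since $H_{2m-1}(G_0)\cong H^1(DP)\neq 0$, it follows that $H$ is nonempty. By Stokes' theorem it meets $\bdry G_0$. Thus $\widetilde G$ and $\bdry\widetilde G$ are connected.

Consider
$$L=\{(x,ry):(x,y)\in\widetilde G,\ 0\leq r\leq 1\}\subset G_0\times\C,$$
which deformation retracts to $G_0$. Away from $H$ it is an interval bundle with boundary $\widetilde G$. Dually to the decomposition above, $G_0$ is built from $\nu$ with handles of index at least $m$. So $L$ is built from $\widetilde G\cup L|_\nu$ with handles of index at least $m+1\geq 3$. Over a tubular neighborhood of $H$, both $L$ and $\widetilde G$ deformation retract to $H$. It follows that
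$$\pi_1(G_0)\cong\pi_1(\widetilde G\cup L|_\nu)\cong\pi_1(\widetilde G\cup L|_{\bdry G_0}).$$
The space $L|_{\bdry G_0}\simeq S^{2m-1}$ is simply connected and meets $\widetilde G$ in $\bdry\widetilde G$. Van Kampen's theorem now gives (3).
\end{proof}

\section{Partial open books}\label{sect5}

Next we find a hypersurface along which a generalized handle can be attached. Let $(P,\lambda_P)$ be a Weinstein domain of dimension $2n-2$. Give $P\times[-1,1]^2$ the Liouville form $\lambda_P+\frac12(p\,dq-q\,dp)$. Its boundary is the open book with page $P$ and trivial monodromy. In this contact manifold put
$$N(P)=\{q\geq 0\},\qquad \Sigma(P)=\bdry N(P)=\{q=0\}.$$
Then $N(P)$ is the {\it contact handlebody} over $P$. Up to an isotopy of its convex boundary, it is the contactization $(P\times[-1,1],dz+\lambda_P)$. We will use the existence of partial open books in the following form.

\begin{thm}[Honda--Huang \cite{HH}]\label{hh}
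Any closed cooriented hypersurface in a contact manifold can be made Weinstein convex by a $C^0$-small isotopy. A compact contact $(2n-1)$-manifold $D$ with Weinstein convex boundary contains a contact handlebody $N(P)$ whose complement is obtained from a collar of $\bdry D$ by attaching contact handles of index at most $n-1$.
\end{thm}

A contact handle of index at most $n-1$ is a standard neighborhood of an isotropic disk. A contact isotopy shrinks it into any neighborhood of the union of its core and the previous handles \cite{HH, Sa}. This makes the complement of $N(P)$ easy to move.

\begin{lem}\label{double}
Let $n\geq 3$. Give $D=S^1\times D^{2n-2}$ any contact structure, and let $O$ be an open collar of $\bdry D$. There are a connected Weinstein domain $P$ and a formal contact embedding $g\co N(P)\to\mathrm{int}\,D$, which is a genuine contact embedding near $\Sigma(P)$, with the following property. The closure $K$ of the complement of its image lies in $O$, and is obtained from a collar of $\bdry D$ by attaching handles of index at most $n-1$. In particular $g$ induces an isomorphism $\pi_1(P)\cong\pi_1(D)=\Z$.
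\end{lem}

\begin{proof}
Move $\bdry D$ slightly into $O$ to make it Weinstein convex, and write $D=N(P)\cup K_0$ as in Theorem \ref{hh}. By general position the cores of the handles of $K_0$ miss $S^1\times\{0\}$. So a smooth isotopy of $D$, fixed near $\bdry D$, moves $K_0$ into $O$. Since it starts at the identity, it can be covered by an isotopy of formal contact embeddings.

We now deform this formal contact embedding $K_0\to O$ to a genuine one, a handle at a time. Suppose it is genuine near the earlier handles. On the next core it restricts to a formal isotropic embedding of a disk in the complement of their image, genuine near the boundary. This is formally isotopic rel boundary to an isotropic embedding. For subcritical disks this is Gromov's h-principle. For Legendrian disks it is the existence h-principle, which holds because $2n-1\geq 5$; see \cite[Chapter 7]{CE} and \cite{Mu}. The isotropic neighborhood theorem makes the embedding contact near the core. We then precompose with a contact isotopy which shrinks the handle into that neighborhood.

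Extend the resulting formal isotopy from $K_0$ to $D$, and let $g$ be the restriction of its final map to $N(P)$. The last assertion, and the connectedness of $P$, hold because the cores of the handles have codimension at least $n\geq 3$.
\end{proof}

\section{Handles of index $2n-2$}\label{sect6}

We can now prove Theorems \ref{thm2} and \ref{thm3}. The essential case is that of a single handle.

\begin{prop}\label{onehandle}
Theorem \ref{thm2} holds when $W$ consists of one handle of index $2n-2$.
\end{prop}

\begin{proof}
Let $U=S^{2n-3}\times D^2\subset Y$ be a neighborhood of the attaching region, and let $O$ be an open collar of $\bdry U$ whose closure misses that region. The union $Q$ of $U\times[0,1]$ and the handle is a ball. It meets $\bdry_+W$ in a solid torus $D\cong S^1\times D^{2n-2}$. We regard $O$ as a collar of the boundary in both $U$ and $D$. By Theorem \ref{bem}, $\xi|_O$ extends to a contact structure on $D$ in the class induced by $J$.

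Lemma \ref{double} provides $P$, $g$ and $K$. The hypersurface $g(\Sigma(P))$ lies in $O$, and hence also in $Y$. So a neighborhood of $\Sigma(P)$ is contact embedded in $Y$. Let $(G,\lambda_G)$ be given by Proposition \ref{cover}, with $m=n-1$.

\smallskip
{\it The generalized handle.} Consider the annulus $A=(\R/4\Z)\times[-\delta,\delta]$ with coordinates $(p,q)$, and the rectangle $A_0=\{|p|\leq 1\}\subset A$. Choose a function $v$ on $\R/4\Z$ with $v(p)=p/2$ for $|p|\leq 1$ and $v'<1$ everywhere. The form
$$\lambda_A=v\,dq-(1-v')q\,dp$$
is a primitive of $dp\wedge dq$ with Liouville field $v\bdry_p+(1-v')q\bdry_q$. This field points out of both $A$ and $A_0$, and it is radial on $A_0$. Put
$$\Omega=P\times A_0,\qquad T=\overline{(G\times A)\setminus\Omega}.$$
With the form $\lambda_G+\lambda_A$, the manifold $T$ is a generalized handle. (Its part over $A\setminus A_0$ is one of the handles introduced by Avdek \cite{Av}.) Its negative boundary is the neighborhood $\{|q|\leq\delta\}$ of $\Sigma(P)$ in $\bdry(P\times[-1,1]^2)$. For small $\delta$ this is contact embedded in $Y$, so by Lemma \ref{glue} we can attach $T$ to $Y$.

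\smallskip
{\it Embedding it in $W$.} Take the hypersurface $(g(\Sigma(P))\times[0,1])\cup g(N(P))$ and push it off $\bdry_+W$. Let $R\subset Q$ be a tubular neighborhood of the result. Then $R\cong N(P)\times[-\delta,\delta]$ is a copy of $\Omega$, and $R\cap Y$ corresponds to $\bdry_-T\subset\bdry\Omega$. Because $g$ is a formal contact embedding, the stable complex structure of $J|_R$ is that of $\Omega$, up to homotopy rel $R\cap Y$. So we may identify $R$, along with its stable complex structure, with the second half of the double
$$D\Omega=\bdry(P\times[-1,1]\times A_0)=\Omega\cup R.$$

This double contains $DP\times A_0$. Identify $\C$ with the interior of $A_0$. A tubular neighborhood of the embedding in Proposition \ref{cover} then gives
$$G\times D^2\longrightarrow G_0\times\C\subset D\Omega.$$
Embed $A$ in $D^2$ as a collar of the boundary, preserving orientation. By Proposition \ref{cover}(1), the resulting embedding of $G\times A$ restricts on $\Omega=P\times A_0$ to the product of the identity of $P$ and an orientation-preserving embedding of the disk $A_0$ in itself. After an ambient isotopy of $D\Omega$ it is therefore the identity on $\Omega$. It then embeds $T$ in $R$, by the attaching map on $\bdry_-T$.

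By Proposition \ref{cover}(2), this embedding respects stable complex structures rel $\bdry_-T$. Now $G$ has a spine of dimension at most $2n-3$, so the pair $(G\times A,\Omega)$ has homotopy dimension at most $2n-2$. By Lemma \ref{stable}, the symplectic form of $T$ lies in the homotopy class of $J|_T$ rel $\bdry_-T$. Thus the union $W_1\subset W$ of $T$ and a collar of $Y$ is Liouville.

\smallskip
{\it The complement.} We claim that $\pi_1(D)\to\pi_1(Q\setminus T)$ is an isomorphism. The closure of $R\setminus T$ is the closure of $D\Omega\setminus(G\times A)$. It is the union of the exterior $F$ of $G\times D^2$ and of $G\times D'$, where $D'$ is the disk inside $A$. These two pieces meet in $\bdry G\times D'$, which is connected.

The spine of $G$ has codimension at least three in $D\Omega$, so $\pi_1(F)\cong\pi_1(D\Omega)\cong\pi_1(P)$. By Proposition \ref{cover}(3), the group $\pi_1(\bdry G)$ maps trivially to $\pi_1(F)$, and the quotient of $\pi_1(G)$ by its normal closure is again $\pi_1(P)$. Hence
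$$\pi_1(R\setminus T)\cong\pi_1(P)*\pi_1(P).$$
One of the two sides $N(P)\times\{\pm\delta\}$ of $R$ lies in $F$ and the other lies in $G\times D'$. They carry the two free factors.

The complement of $R$ in $Q$ has two components, one adjacent to each side. One deformation retracts to $D$. The other is the union of the handle and a product over $U\setminus K$. It is simply connected, because $U$ is simply connected and the handles of $K$ have cores of codimension at least three. Gluing on these components kills one free factor and identifies the other with $\pi_1(D)$. This proves the claim.

\smallskip
{\it The remaining handles.} View the closure of $Q\setminus W_1$ as a cobordism starting from $D$, which is a product along $\bdry D$. By the claim and handle trading \cite{Wa}, it has a decomposition without 0- or 1-handles. Also by the claim, its 2-handles are attached along circles which are null-homotopic in $D$. Their cores are 2-disks in the ball $Q$, whose dimension is at least six. By general position they are isotopic to a collection of trivial disks.

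The other handles have index at least three. Turning them over, we see that the exterior of the disks in $W$ is built from $W_1$ with handles of index at most $2n-3$. It is Liouville by Theorem \ref{thm1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Attach the handles of index at most $2n-3$ by Theorem \ref{thm1}. Attach the others one at a time by Proposition \ref{onehandle}. The trivial disks produced at each step can be isotoped away from the remaining attaching regions, so they stay trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $X_1\subset X_2\subset\cdots$ be regular sublevel sets which exhaust $X$. We construct nested Liouville domains $X_i'$, where $X'_i$ is the exterior in $X_i$ of trivial disks lying outside $X_{i-1}$. Theorem \ref{thm2} gives $X_1'$. Replacing the neighborhood of a trivial disk amounts to attaching a handle of index $2n-2$. So the cobordism from $\bdry X_i'$ to $\bdry X_{i+1}$ has type at most $2n-2$, and Theorem \ref{thm2} extends the Liouville form from $X_i'$ to some $X'_{i+1}$.

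Since $X_i\subset X'_{i+1}$, these domains exhaust $X$. The homotopies of $J$ are eventually constant on each compact set, so they combine to a homotopy on $X$. Finally, at each stage insert a collar of $\bdry X_i'$ which the Liouville flow takes time one to cross. Then the Liouville field is complete.
\end{proof}

Corollary \ref{cor} follows at once. In case (1), handle trading from the boundary removes all handles of index $2n-1$ and $2n$, and (2) is a special case of (1). In case (3), add a fiberwise positive definite quadratic form to a Morse function on the base.

\end{document}
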